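\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\hh}{[[\hbar]]}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\act}{\triangleright}
\DeclareMathOperator{\op}{op}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Har}{Har}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Ad}{Ad}

\begin{document}

\title{Quantization of Poisson principal bundles and of Lie bialgebroids}
\author{Claude}
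\date{Autonomous unpublished manuscript}

\begin{abstract}
Poisson principal bundles are the up to homotopy actions of Lie
bialgebras. We quantize all of them to Hopf--Galois extensions,
answering a question of \v Severa. More generally, we quantize every
proper Poisson action of a Poisson Lie group and classify the
quantizations. With the same tools we prove Xu's conjecture that every
Lie bialgebroid has a quantization.
\end{abstract}

\maketitle

In the terminology of \v Severa \cite{S}, an \emph{up to homotopy
Poisson action} (HPA) of a Lie bialgebra
$(\mathfrak g,\mathfrak g^*)$ on a manifold $M$ is a Poisson principal
bundle over $M$ whose structure group $G^*$ integrates $\mathfrak g^*$.
Every Poisson action gives an HPA. The main theorem of \cite{S}
quantizes HPAs when $G^*$ is the vector space $\mathfrak g^*$ and the
HPA is formally close to a true action. It is asked there whether a
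general HPA can be quantized to a Hopf--Galois extension. We show that
it always can, for any $G^*$ and any bundle (Theorem \ref{thm:galois}).
In fact the action on the total space need not be free: all proper
Poisson actions can be quantized, and their quantizations can be
classified (Theorem \ref{thm:proper}). Infinitesimally, an HPA is a
transitive Lie bialgebroid. Here transitivity can be dropped as well:
we quantize all Lie bialgebroids (Theorem \ref{thm:xu}), as conjectured
by Xu \cite{X} (see also \cite{Mo}).

Several special cases are known. Dolgushev \cite{Do} treats groups with
zero Poisson structure that preserve a connection, Esposito and
de~Kleijn \cite{EdK} treat triangular Lie bialgebras, and Halbout
\cite{Ha} treats free actions of simply connected coboundary groups, in
the language of quasi-Poisson manifolds. Some homogeneous spaces are
quantized in \cite{EK3}, and triangular Lie bialgebroids in
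\cite{X,Ca}. The closest general result is due to Pridham \cite{Pr},
who quantizes 1-shifted coisotropic structures, to which both of our
problems are related \cite{Sa}. Its output is an $E_2$-algebra acting
on a curved $A_\infty$-algebra, up to quasi-isomorphism. Our task is to
produce strict objects: star products, coactions of a fixed quantum
group, and bialgebroids. We do not use Pridham's theorem. We rely on
Tamarkin's approach to formality \cite{T}, in the natural form found by
Dolgushev, Tamarkin and Tsygan \cite{DTT}, and on the quantization
functor of Pulmann and \v Severa \cite{PS}. The idea of applying
dequantization to equivariant problems appears already in \cite{Ha}.

\section{Poisson actions and quantum actions}\label{sec:def}

We work over $\R$. Tensor products over $\R\hh$ are completed, we write
$\Delta u=u_1\otimes u_2$, and $v\wedge w=v\otimes w-w\otimes v$ for
vectors. Except in Section \ref{sec:xu}, spaces of smooth functions are
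tensored as nuclear Fr\'echet spaces, so that
$C^\infty(X)\otimes C^\infty(Y)=C^\infty(X\times Y)$.

Let $K$ be a Poisson Lie group, not necessarily connected, with Lie
algebra $\fk$; for an HPA, $K=G^*$. Let $z_k\in\bigwedge^2\fk$ be the
right translate of its Poisson bivector at $k$. Let $K$ act on a
manifold $X$ from the right. It acts on $A=C^\infty(X)$ by
$(kf)(x)=f(xk)$, and on operators by conjugation, $v\mapsto{}^kv$. Let
$\rho:\fk\to\fX=\Gamma(TX)$ be the infinitesimal action. The action is
Poisson for a Poisson structure $\pi$ iff ${}^k\pi=\pi+\rho(z_k)$.
Accordingly, a \emph{formal Poisson action} is a
$\pi\in\hbar\Gamma(\bigwedge^2TX)\hh$ with
\[
[\pi,\pi]=0,\qquad {}^k\pi=\pi+\hbar\rho(z_k).
\]
Two of them are \emph{equivalent} if they are related by
$\exp(\hbar\fX^K\hh)$.

To define the quantum counterpart we need a quantum group. The theorem
of \cite{PS} gives universal formulas that deform any Poisson Hopf
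algebra $H$, in a $\mathbb Q$-linear symmetric monoidal category, to a
Hopf algebra $H[[t]]$. The unit and counit are unchanged, and the
commutator is $t\{\,,\}+O(t^2)$. We fix these formulas once and for
all. Their transposes deform a co-Poisson Hopf algebra $(H,\delta)$ to
a Hopf algebra $(H[[t]],*,\Delta_t)$ with
$\Delta_t-\Delta_t^{\rm op}=t\delta+O(t^2)$. The coefficient of $t^n$
is built from the structure maps of $H$ and contains $\delta$ exactly
$n$ times. Thus morphisms and derivations of co-Poisson Hopf algebras
are, \emph{as the same linear maps}, morphisms and derivations of their
quantizations.

\begin{lem}\label{lem:S}
Let $S\subset H$ be a Hopf subalgebra on which $\delta$ vanishes. For
$s,s'\in S$ and $u\in H$ we have $s*u=su$, $u*s=us$ and
$\Delta_t(sus')=\Delta(s)\Delta_t(u)\Delta(s')$.
\end{lem}

\begin{proof}
We recall the construction \cite{PS,S2}. Let $N_n$ be the coinvariants
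of $H^{\otimes n}$ under the diagonal left multiplication. Then
$N_2\cong H$ via $x\otimes y\mapsto\mathsf S(x)y$, where $\mathsf S$ is
the antipode. The coproduct $N_2\to N_4\to N_2\otimes N_2$ doubles both
factors and exchanges the middle two. The product is
$N_2\otimes N_2\cong N_3\to N_2$, where the isomorphism comes from
doubling the middle factor of $N_3$ and the arrow applies the counit to
it. These maps are deformed by inserting associators and braidings,
which are series in the infinitesimal braidings. The latter are built
from left multiplications and from the coaction
$u\mapsto\delta(u_1)(\mathsf S(u_2)\otimes1)$ on the individual
factors. They therefore commute with right multiplication by $S$ in
each factor. This gives the formula for $\Delta_t$, as well as
$(su)*(vs')=s(u*v)s'$. Now put $u=1$ or $v=1$.
\end{proof}

Let $\mathcal O_\hbar(K)$ be the quantization of $C^\infty(K)$, with
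$t=\hbar$. The distributions on $K$ with finite support form a
co-Poisson Hopf algebra $\cE=\R K\ltimes U\fk$, with
$\delta k=z_k\,(k\otimes k)$. Its quantization $\cE_\hbar$ is paired
with $\mathcal O_\hbar(K)$.

A \emph{quantum action} is a bidifferential star product $\star$ on
$X$, with unit $1$, and a map
\[
c:A\hh\to C^\infty(X\times K)\hh,\qquad c(f)(\cdot,k)=c_k(kf),
\]
making $(A\hh,\star)$ an $\mathcal O_\hbar(K)$-comodule algebra. Here
$c_k=1+O(\hbar)$ is a series of differential operators with $c_k1=1$,
whose coefficients are smooth in $k$ and have order bounded
independently of $k$. The comodule algebra axioms hold iff
$u\act f=\langle c(f),u\rangle$ defines an $\cE_\hbar$-module algebra,
because $\cE$ separates functions on $K$. \emph{Equivalences} are, as
usual, series $1+O(\hbar)$ of differential operators that fix $1$.

\begin{thm}\label{thm:proper}
Let a Poisson Lie group $K$ act properly on $X$. There is a bijection
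between the equivalence classes of formal Poisson actions and the
equivalence classes of quantum actions. Under it,
$\pi=\hbar\pi_1+\cdots$ corresponds to a star product with
$f\star g-g\star f=\hbar\pi_1(df,dg)+O(\hbar^2)$. In particular, every
proper Poisson action has a quantization.
\end{thm}

This covers, for example, all Poisson actions of compact groups and all
Poisson homogeneous spaces with compact stabilizers. The proof takes
the next two sections.

Properness is used only for averaging. There is a $\chi\in A$ with
$\int_Kk\chi\,dk=1$ for a left Haar measure, the integral being,
locally on $X$, over a compact set. Consider sections of an equivariant
vector bundle over $X$ or $X\times X$ (in the second case $\chi$ is
pulled back from the first factor). The map
$v\mapsto\int{}^k(\chi v)\,dk$ projects them to invariant sections.
Moreover, for any smooth $K$-family of sections $b$,
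\begin{equation}\label{eq:avg}
b_{kl}=b_k+{}^kb_l\quad\Longrightarrow\quad b_k=v-{}^kv,
\quad\text{where }v=\int_K(l\chi)\,b_l\,dl .
\end{equation}

\section{Polydifferential operators as a Lie bialgebra}\label{sec:ham}

Let $T=\Gamma(\bigwedge TX)$. Let $D=\bigoplus_{n\geq0}D^n$ be the
Hochschild complex of polydifferential operators of finite order that
vanish when an argument is constant; $D^0=A$. We view the elements of
$D[1]$ as multilinear operations on $A[1]$. The product of $A$ is
$m(sa,sb)=s(ab)$, where $s$ is the shift.

The tensor coalgebra $\cH=T^c(D[1])$ is a dg Hopf algebra \cite{GV}.
Put $\op u=\epsilon(u)\,\mathrm{id}+\pr u$, where $\pr$ is the
projection to $D[1]$. For homogeneous $u$, with $\op u$ of arity $n$,
the product and the differential are determined by
\begin{equation}\label{eq:op}
\begin{aligned}
\op(uv)&=\op u\circ(\op v_1\otimes\dots\otimes\op v_n),\\
\op(du)&=m\circ(\op u_1\otimes\op u_2)-(-1)^{|u|}\op(u)\{m\}.
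\end{aligned}
\end{equation}
Here $\{m\}$ is the sum of all insertions of $m$, and for $n=0$ the
first formula reads $\op(uv)=\op(u)\epsilon(v)$. If $m+\gamma$ is a
star product, the differential $d_\gamma=d+[\gamma,\cdot\,]$ satisfies
(\ref{eq:op}) with $m+\gamma$ in place of $m$.

Let $\fa$ be a dg Lie bialgebra whose cobracket is conilpotent (over
$\R\hh$: conilpotent modulo each $\hbar^n$). In the quantization
formulas for $U\fa\cong S\fa$ one can move all cobrackets to the
inputs. The series therefore converge at $t=1$, and give a dg Hopf
algebra $Q(\fa)$.

For a non-unital dg Gerstenhaber algebra $\cG$, let $\Har\cG$ be the
cofree conilpotent Lie coalgebra on $\cG[1]$, i.e.~the space of
nonempty words modulo shuffles. It is a dg Lie bialgebra. Its bracket
extends that of $\cG[1]$, and its differential has components
$sx\mapsto s\,dx$ and $[sx|sy]\mapsto(-1)^{|x|}s(xy)$. The functor
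$\Har$ has a left adjoint $\CE\fa=S^{\geq1}(\fa[-1])$, whose
differential is $dx+\delta x$ on $x\in\fa^0$.

The next theorem is due to Tamarkin \cite{T}; see also \cite{Hi,GH}.
It rests on the invertibility of the quantization of Lie bialgebras
\cite{EK}, which holds for every universal quantization \cite{EE}, and
so for ours.

\begin{thm}\label{thm:T}
The cofree conilpotent Lie coalgebra $\fL$ on $D[1]$ has a structure of
a dg Lie bialgebra, and there is an isomorphism of dg Hopf algebras
$Q(\fL)\cong\cH$ which is the identity on $D[1]$. All the components of
these maps are universal finite expressions in the braces, the cup
product and the Hochschild differential. The differential of $\fL$
begins with the Hochschild differential and the symmetrized cup
product, and the bracket begins with the Gerstenhaber bracket.
\end{thm}

By naturality, the words in $D^{\geq1}[1]$ form $\fL^+\subset\fL$ and
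$\cH^+\subset\cH$, with $Q(\fL^+)\cong\cH^+$. By Lemma \ref{lem:S}, the
commutator with $x\in D[1]$ is the same map in $U\fL$ and in $\cH$.
Hence $Q(\fL,d_\gamma)=(\cH,d_\gamma)$. For a vector field $x$,
(\ref{eq:op}) shows that this commutator is the Lie derivative.

Suppose now that $K$ acts properly, and choose an invariant torsion-free
connection. Its exponential map identifies $D^n$ with the sum of the
spaces $\Gamma(S^{j_1}TX\otimes\dots\otimes S^{j_n}TX)$, $j_i\geq1$,
and $D$ with the fibrewise cobar complex of the symmetric coalgebra. So
the Hochschild--Kostant--Rosenberg (HKR) map $T\to D$ is a continuous
equivariant homotopy equivalence. All our spaces are now direct sums of
nuclear Fr\'echet spaces. We complete tensor products summand by
summand, and our maps send each summand continuously to finitely many
summands. Theorem \ref{thm:T} extends to this setting by continuity.

Let $\Xi$ be the span of those words in functions and vector fields
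that contain at most one vector field. The following proposition is an
equivariant smooth version of the main construction of \cite{DTT}.

\begin{prop}\label{prop:zig}
The space $\Xi$ is a dg Lie subbialgebra of both $\Har T$ and $\fL$,
with the same induced structure. The resulting maps
\[
T\longleftarrow\CE\Xi\longrightarrow\CE\fL\longleftarrow D,
\qquad D^{\geq1}\longrightarrow\CE\fL^+
\]
are equivariant homotopy equivalences. In cohomology, a bivector $\pi$
corresponds to the cochain $-\pi/2$. The same holds for algebraic
tensor products and trivial $K$.
\end{prop}

\begin{proof}
Functions have degree $-1$ in $D[1]$, vector fields have degree $0$,
and there is nothing in degrees below $-1$. So, apart from the products
and brackets shared with $\Har T$, only two components can be nonzero
on $\Xi$. They are a component of the differential on $[v|a|b]$, and a
component of the bracket of $w$ with $[v|a]$, where $v,w\in\fX$ and
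$a,b\in A$. By universality they have the form
\[
\theta(v,a,b)=\lambda_1v(a)b+\lambda_2a\,v(b),\qquad
\theta_w(v,a)=\lambda_3v(w(a))+\lambda_4w(v(a)).
\]
The equation $d^2=0$ gives
\[
0=-\theta(av,b,c)+\theta(v,ab,c)-\theta(v,a,bc)+\theta(v,a,b)c
=\lambda_1v(a)bc-\lambda_2ab\,v(c),
\]
so $\theta=0$. Since $[w,\cdot\,]$ commutes with $d$, we then get
\[
0=\theta_w(av,b)-\theta_w(v,ab)+\theta_w(v,a)b
=-(\lambda_3+\lambda_4)v(a)w(b)-\lambda_3w(a)v(b),
\]
so $\theta_w=0$. This proves the first claim.

A complex with a split exhaustive filtration, bounded below, is
contractible if its graded pieces are. The contraction is a locally
finite series in theirs, so it inherits continuity and equivariance.
Filter $\CE\fL$ by the number $n$ of letters. The $n$-th graded piece
is obtained by tensoring $D^{\otimes n}$ over $S_n$ with the arity $n$
part of the Koszul complex of the commutative and Lie operads. That
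part is contractible for $n>1$. Hence $D\to\CE\fL$ is an equivalence.
For the same reason so are $D^{\geq1}\to\CE\fL^+$ and
$\CE\Har A\to A$.

Put $\tilde A=\R\oplus\CE\Har A$, $A_+=\R\oplus A$ and $BA=T^c(A[1])$.
The words of $\Xi$ with one vector field form $BA\otimes\fX$. So the
part of $\CE\Xi$ with $n\geq1$ vector fields is, up to a shift, the
antisymmetric part of a twisted tensor product
$\tilde A\otimes(BA\otimes\fX)^{\otimes n}$. Filtering by the length in
$BA$, we may replace $\tilde A$ by $A_+$. We obtain the $n$-th tensor
power over $A_+$ of the bar resolution
$A_+\otimes BA\otimes\fX\to\fX$.

By averaging, choose an invariant smooth family of linear maps
$\kappa_{x,y}:T_xX\to T_yX$ with $\kappa_{x,x}=1$. It gives an
equivariant $A$-linear section $\fX\to A\otimes\fX$ of the
multiplication, $v\mapsto\kappa_{x,y}v(x)$. (For algebraic tensor
products such a section exists because $\fX$ is projective.) Applied to
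the last factor, this section contracts the bar resolution to $\fX$,
$A_+$-linearly. So the tensor power is equivalent to
$\Gamma(TX^{\otimes n})$, and $\CE\Xi\to T$ is an equivalence.

Finally, the differentials of two-letter words show that the product in
the cohomology of $\CE\fL$ is the cup product. In particular
$v\wedge w$ is cohomologous to $-\frac12(v\otimes w-w\otimes v)\in D^2$.
The map $\CE\Xi\to\CE\fL$ is multiplicative and is the identity on $A$
and $\fX$, so in cohomology it is the HKR isomorphism, up to signs.
Both complexes are equivariantly equivalent to $T$, which has zero
differential. The map is therefore an equivariant equivalence.
\end{proof}

\section{Quantization of proper Poisson actions}\label{sec:proper}

The plan is to carry the equation of a Poisson action from $T$ to
$\CE\fL^+$. There it will describe a morphism of co-Poisson Hopf
algebras, which we can quantize.

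Let $\cG$ be any of the dg Gerstenhaber algebras in the diagram
\begin{equation}\label{eq:zig}
T\longleftarrow\CE\Xi\longrightarrow\CE\fL\longleftarrow\CE\fL^+ .
\end{equation}
Each contains $\fX$, and $\xi\in\fk$ acts on it by $[\rho\xi,\cdot\,]$.
Call $\Pi\in\hbar\cG^2\hh$ \emph{admissible} if
\begin{equation}\label{eq:adm}
d\Pi+[\Pi,\Pi]/2=0,\qquad{}^k\Pi=\Pi-\hbar\rho(z_k).
\end{equation}
Two such elements are \emph{equivalent} if they are related by a gauge
transformation from $\exp(\hbar(\cG^1)^K\hh)$. For $\cG=T$ the
admissible elements are the $-\pi$, with $\pi$ a formal Poisson action.

\begin{lem}\label{lem:GM}
The maps (\ref{eq:zig}) induce bijections between the equivalence
classes of admissible elements.
\end{lem}

\begin{proof}
By Proposition \ref{prop:zig}, each of these maps $f:\cG\to\cG'$
induces an isomorphism on the cohomology of invariants in positive
degrees. (For the last map, note that $D=A\oplus D^{\geq1}$ as a
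complex.) By (\ref{eq:avg}) on $X\times X$, there is a $p$ in the
completed exterior square of $\fX$ with ${}^kp=p-\rho(z_k)$. It defines
a closed element of each $\cG^2$. So the solutions of the second
equation in (\ref{eq:adm}) are $\hbar p$ plus invariant elements.

For such a $\Pi$, the operator $d+[\Pi,\cdot\,]$ preserves invariants,
since they commute with $\rho(\fk)$. The curvature
$R=d\Pi+[\Pi,\Pi]/2$ is invariant too. Indeed, differentiation in $k$
gives $[\Pi,\rho\xi]=\hbar\rho(\delta\xi)$, whence
\[
{}^kR-R=\hbar^2\rho\bigl([z_k,z_k]/2-\delta z_k\bigr).
\]
The argument of $\rho$ depends only on $K$. It vanishes, as one sees by
taking for $\Pi$ the Poisson bivector of $X=K$ times $-\hbar$.

We can now run the induction of Goldman and Millson \cite{GM} in the
invariant subcomplexes. Let $\Pi'$ be admissible, and suppose that
$R\equiv0$ and $f\Pi\equiv\Pi'$ modulo $\hbar^n$. The
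$\hbar^n$-coefficient of $R$ is a cocycle with exact image, so we can
remove it by correcting $\Pi$ at order $\hbar^n$. The
$\hbar^n$-coefficient of $f\Pi-\Pi'$ is then a cocycle. We remove it by
adding a cocycle to $\Pi$ and gauge transforming $\Pi'$. This proves
surjectivity.

For injectivity, let $e^y\cdot f\Pi_1=f\Pi_2$, with $y\equiv0$ and
$\Pi_1\equiv\Pi_2$ modulo $\hbar^n$. By the isomorphisms on $H^2$ and
$H^1$, we can write the $\hbar^n$-coefficients of $\Pi_2-\Pi_1$ and of
$y$ as $-dv$ and $fv+dw$. Replace $\Pi_1$ by $e^{\hbar^nv}\cdot\Pi_1$,
and $e^y$ by $e^ye^{-\hbar^n(dw+[f\Pi_1,w])}e^{-\hbar^nfv}$. The middle
factor fixes $f\Pi_1$, so the equation still holds, and the congruences
now hold modulo $\hbar^{n+1}$.
\end{proof}

Let us describe the admissible elements of $\CE\fL^+$. Put
$\mathfrak n=(\fL^+)^0$, so that the degree 2 part of $\CE\fL^+$ is
$(\fL^+)^1\oplus\bigwedge^2\mathfrak n$. The full gauge group is
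$\mathbf G=\exp(\hbar\mathfrak n\hh)\subset U\mathfrak n\hh$. The
inclusion $D^{\geq1}\to\CE\fL^+$ is, after a shift, a quasi-isomorphism
of dg Lie algebras. So every Maurer--Cartan element has the form
$g\cdot\gamma$, where $g\in\mathbf G$ and $m+\gamma$ is a star product.
The formula for the gauge action gives
\[
g\cdot\gamma=\mu-Z(g),\qquad\mu=g\gamma g^{-1}-(dg)g^{-1},\qquad
Z(g)=\delta(g)\,(g^{-1}\otimes g^{-1}),
\]
with products taken in $U\fL^+$. This element is admissible iff
\begin{align}
{}^kZ(g)&=Z(g)+\hbar\rho(z_k),\label{eq:a}\\
{}^k\mu&=\mu.\label{eq:b}
\end{align}
We shall see that (\ref{eq:a}) produces a coaction, and that
(\ref{eq:b}) expresses its compatibility with the star product.

Consider the co-Poisson Hopf algebra $\R K\ltimes U\fL^+$, with
$\delta k=0$. By Lemma \ref{lem:S}, its quantization converges at $t=1$
and equals $\mathbf H=\R K\ltimes\cH^+$. Extend $\op$ to $\mathbf H$ by
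$\op(uk)=\op(u)\circ(k\otimes\dots\otimes k)$. In degree $0$ it is a
representation on $A$. For $g\in\mathbf G$ define a morphism of
cocommutative Hopf algebras
\[
\phi_g:\cE\hh\to(\R K\ltimes U\fL^+)\hh,\qquad
k\mapsto g^{-1}kg,\quad\xi\mapsto g^{-1}\rho(\xi)g .
\]

\begin{lem}\label{lem:phi}
Suppose that $g$ satisfies (\ref{eq:a}).
\begin{enumerate}
\item The operators $\op\phi_g(u)$ come from a coaction $c^g$ of the
form required in Section \ref{sec:def}. This coaction determines
$\phi_g$.
\item A star product $m+\gamma$ forms a quantum action with $c^g$ iff
(\ref{eq:b}) holds.
\end{enumerate}
\end{lem}

\begin{proof}
The cocycle property $Z(gh)=Z(g)+\Ad_gZ(h)$ gives
\[
Z(g^{-1}kg)=\Ad_{g^{-1}}\bigl({}^kZ(g)-Z(g)\bigr)=\hbar\,\phi_g(z_k).
\]
Likewise, the derivative of (\ref{eq:a}) gives
$\delta\phi_g(\xi)=\hbar\phi_g(\delta\xi)$. So $\phi_g$ is a co-Poisson
morphism for the cobracket $\hbar\delta$ on $\cE\hh$. The same linear
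map is therefore a morphism of Hopf algebras
$\cE_\hbar\to\mathbf H\hh$, and $\op\phi_g$ makes $A\hh$ an
$\cE_\hbar$-module.

We have $\op\phi_g(k)=c_k\circ k$, where $c_k=\op(g^{-1}\,{}^kg)$ is
smooth in $k$ and has coefficients of bounded order. This defines
$c^g$. For $u\in\cE$ and $\xi\in\fk$, Lemma \ref{lem:S} gives
\[
\frac{d}{dr}\Big|_{r=0}\op\phi_g(ue^{r\xi})
=\op\bigl(\phi_g(u)g^{-1}[\rho\xi,g]\bigr)+\op\phi_g(u)\circ\rho\xi
=\op\phi_g(u\xi).
\]
By induction on the order of the distribution $u$, it follows that
$\op\phi_g(u)f=\langle c^g(f),u\rangle$. Hence $c^g$ is a coaction.

The coalgebra $\mathbf H$ is the direct sum of the cofree coalgebras
$\cH^+k$, and $\phi_g$ maps $(U\fk)k$ to $\cH^+k$. So the coalgebra map
$\phi_g$ is determined by $\op\phi_g$. For the same reason, the
coderivation $d_\gamma\phi_g$ along $\phi_g$ vanishes iff
$\op(d_\gamma\phi_g)=0$. (Here $dk=0$.) By (\ref{eq:op}), the last
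equation says that $\star=m+\gamma$ satisfies
$u\act(a\star b)=(u_1\act a)\star(u_2\act b)$.

On the other hand, $d_\gamma$ is the same linear map before and after
quantization, so we may compute it in $\R K\ltimes U\fL^+$. There
\[
d_\gamma\phi_g(k)=g^{-1}(\mu-{}^k\mu)kg,\qquad
d_\gamma\phi_g(\xi)=g^{-1}[\mu,\rho\xi]g .
\]
These vanish for all $k$ and $\xi$ iff (\ref{eq:b}) holds.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:proper}]
To an admissible element $g\cdot\gamma$ we assign the quantum action
$(m+\gamma,c^g)$. By Lemma \ref{lem:GM}, it is enough to show that this
gives a bijection on equivalence classes.

\emph{The map is well defined.} Multiplying $g$ on the left by an
invariant element does not change $\phi_g$. If
$g\cdot\gamma=g'\cdot\gamma'$, then $h=g^{-1}g'$ satisfies
$h\cdot\gamma'=\gamma$, so $Z(h)=0$. Thus $\log h$ has zero cobracket,
i.e.~$h\in\exp(\hbar D^1\hh)$. By Lemma \ref{lem:S},
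$\phi_{g'}=h^{-1}*\phi_g*h$, so $h$ is an equivalence of the two
quantum actions. Conversely, every equivalence of quantum actions is
such an $h$, and can be absorbed by replacing $(g,\gamma)$ with
$(gh,h^{-1}\cdot\gamma)$.

\emph{The commutator is as claimed.} The maps (\ref{eq:zig}) and all
gauge transformations preserve the cohomology class of the coefficient
of $\hbar$. We start from $-\pi$, so by Proposition \ref{prop:zig} the
leading term of $\gamma$ is cohomologous to $\pi_1/2$.

\emph{The map is injective.} If $g\cdot\gamma$ and $g'\cdot\gamma'$
give equivalent quantum actions, we may assume that $\gamma=\gamma'$
and $c^g=c^{g'}$. Then $\phi_g=\phi_{g'}$, so $g'g^{-1}$ commutes with
$K$. The two admissible elements are therefore equivalent.

\emph{The map is surjective.} Let $(\star,c)$ be a quantum action. The
first-order commutator $\pi_1$ of $\star$ makes the action of $K$
Poisson. Applying the construction above to $\hbar\pi_1$, we get some
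$g$ satisfying (\ref{eq:a}). Suppose that
$c_k-c^g_k=\hbar^nb_k+O(\hbar^{n+1})$. Both $c$ and $c^g$ define
$\cE_\hbar$-modules, and $k*l=kl+O(\hbar)$, so $b_{kl}=b_k+{}^kb_l$. By
(\ref{eq:avg}), $b_k=v-{}^kv$ with $v\in D^1$. After the equivalence
$e^{-\hbar^nv}$ we have $c\equiv c^g$ modulo $\hbar^{n+1}$. In the
limit, $(\star,c)$ becomes a quantum action $(m+\gamma,c^g)$. By Lemma
\ref{lem:phi}, $g\cdot\gamma$ is admissible.
\end{proof}

\section{Up to homotopy actions as Hopf--Galois extensions}

We can now answer the question of \cite{S}. Let $p:P\to M$ be a
principal $K$-bundle. Put $B=C^\infty(P)\hh$ and
$A_\hbar=C^\infty(M)\hh$. Given star products on $P$ and $M$ and an
algebra map $i:A_\hbar\to B$, let $B\otimes_{A_\hbar}B$ be the cokernel
of
\[
C^\infty(P\times M\times P)\hh\to C^\infty(P\times P)\hh,\qquad
b\otimes a\otimes b'\mapsto b\star i(a)\otimes b'-b\otimes i(a)\star b'.
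\]

\begin{thm}\label{thm:galois}
Every Poisson principal $K$-bundle $P\to M$ has a quantization
$(B,\star,c)$. For each quantization there are a star product on $M$,
quantizing its Poisson structure, and an algebra isomorphism
$i=p^*+O(\hbar)$ from $A_\hbar$ onto $\{b\in B\mid c(b)=b\otimes1\}$.
The map
\[
B\otimes_{A_\hbar}B\to B\otimes\mathcal O_\hbar(K),\qquad
b\otimes b'\mapsto(b\otimes1)\,c(b'),
\]
is bijective. Thus $B$ is an $\mathcal O_\hbar(K)$-Galois extension of
$A_\hbar$.
\end{thm}

\begin{proof}
The action on $P$ is proper, so Theorem \ref{thm:proper} gives a
quantization. We construct $i$ as a series of differential operators
along $p$, with $i(1)=1$, starting from $p^*$. Suppose that
$k\act i(a)-i(a)=\hbar^nb_k(a)+O(\hbar^{n+1})$ for all $k$. Then $b$ is
a cocycle with values in differential operators of bounded order along
$p$. By (\ref{eq:avg}), $b_k=v-{}^kv$, and replacing $i$ by
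$i+\hbar^nv$ removes the error.

In the limit, $i$ is injective and takes values in the coinvariants.
The leading term of a coinvariant element is a $K$-invariant function,
so $i$ is onto them. They form a subalgebra, and we transport its
product to $A_\hbar$. Composing $i$ with the pullback by a local
section of $P$ shows that this product is bidifferential. Its
first-order commutator is the Poisson bracket of $M$.

It remains to show that the complex
\[
C^\infty(P\times M\times P)\hh\to C^\infty(P\times P)\hh
\to C^\infty(P\times K)\hh\to0
\]
is exact, and it is enough to do so modulo $\hbar$. There the second
map is the restriction to the closed submanifold
$P\times_MP\cong P\times K$, so it is onto. Choose an embedding
$(x_1,\dots,x_N):M\to\R^N$. The ideal of $P\times_MP$ is generated by
the functions $p^*x_j\otimes1-1\otimes p^*x_j$, and their multiples lie
in the image of the first map.
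\end{proof}

The proof applies equally to formal Poisson actions on $P$. The HPAs
$\sigma^0+\sigma^1+\sigma^2$ quantized in \cite{S} are of this kind:
after rescaling the fibres they become the formal Poisson actions
$\sigma^0+\hbar\sigma^1+\hbar^2\sigma^2+\hbar\pi_{\mathfrak g^*}$ on
$M\times\mathfrak g^*$. Also, any Poisson action of
$(\mathfrak g,\mathfrak g^*)$ on $M$ makes $M\times G^*$ a Poisson
principal bundle \cite[Section 6]{S}. So \emph{every} Poisson action of
a Lie bialgebra, proper or not, has a quantization up to homotopy.

\section{Quantization of Lie bialgebroids}\label{sec:xu}

In this section $X=M$, no group acts, and tensor products over $\R$ are
algebraic. Let $E\to M$ be a Lie algebroid with anchor $\rho$, and let
$\cG=\Gamma(\bigwedge E)$ be its Gerstenhaber algebra. A \emph{Lie
bialgebroid} structure on $E$ is a degree 1 derivation $d_*$ of the
product and the bracket of $\cG$, with $d_*^2=0$.

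The enveloping algebra $UE$ is a bialgebroid over $A=C^\infty(M)$.
Following \cite{X}, a \emph{quantization} of $(E,d_*)$ is a bialgebroid
$U\cong UE\hh$ over an algebra $A_\hbar=(A\hh,\star)$, which reduces to
$UE$ modulo $\hbar$ and has classical limit $d_*$. (Bialgebroids are
called Hopf algebroids in \cite{X}.) The last condition means that the
source $\alpha$, the target $\beta$ and the coproduct satisfy
\begin{equation}\label{eq:lim}
\begin{gathered}
\alpha(f)-\beta(f)=\hbar\,d_*f+O(\hbar^2),\\
\Delta\xi=\xi\otimes1+1\otimes\xi+\hbar\Delta^1\xi+O(\hbar^2),\qquad
\Delta^1\xi-(\Delta^1\xi)^{\rm op}=d_*\xi,
\end{gathered}
\end{equation}
for $f\in A$ and $\xi\in\Gamma(E)$.

\begin{thm}\label{thm:xu}
Every Lie bialgebroid has a quantization, with $\star$ a bidifferential
star product.
\end{thm}

We shall replace $E$ by a dg Lie bialgebra in non-positive degrees,
quantize it, and let the result act on $A_\hbar$ up to homotopy. The
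bialgebroid $U$ will be the zeroth cohomology of a two-sided crossed
product.

Let $\cG_\hbar=(\cG\hh,\hbar d_*)$. Define the \emph{height} of a word
$[x_1|\dots|x_n]$ in $\Har\cG_\hbar$ to be $\sum\max(|x_i|-1,0)$, with
degrees taken in $\cG$. The differential is $d'+d''$, where $d'$
preserves the height and $d''$ raises it by one. Namely, $d''$
multiplies letters of positive degree and applies $\hbar d_*$ to them,
while $d'$ consists of the operations on letters from $A$.

\begin{lem}\label{lem:kos}
Modulo $\hbar$, the cohomology of $d''$ is concentrated in height $0$.
\end{lem}

\begin{proof}
The Harrison complex is a direct summand of the bar complex, so we may
work with the latter. Modulo $\hbar$, the letters from $A$ are inert,
and merely cut a word into shorter words. The claim thus amounts to the
Koszulness of the graded $\R$-algebra $\R\oplus\cG^{\geq1}$.

Since $E$ is a direct summand of a trivial bundle $M\times W$, this
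algebra is a retract of $\R\oplus(A\otimes\bigwedge^{\geq1}W)$. It
suffices to treat the latter. Filter $A$ by $\R\subset A$, so that
$\gr A$ is a square-zero extension of $\R$. The associated graded
algebra is then a directed union of Segre products of $\bigwedge W$
with algebras $\R[y_0,y_1,\dots,y_r]/(y_iy_j:i,j\geq1)$. Both factors
are Koszul, hence so is their Segre product \cite[Chapter 3]{PP}.
\end{proof}

Let $\fe$ be the kernel of $d''$ in height $0$. By the lemma, $\fe$ is
a direct summand of the $\R\hh$-module $\Har\cG_\hbar$, and every
cocycle of height $0$ modulo $\hbar^n$ lifts to it. By the K\"unneth
formula it is a Lie subcoalgebra. It is also closed under the
differential and the bracket: the words of height $0$ form a Lie
subalgebra, and $\fe$ consists of those of its elements whose
differential stays in it. So $\fe$ is a conilpotent dg Lie bialgebra in
degrees $\leq0$.

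For a dg Lie bialgebra $\mathfrak b$, the Chevalley--Eilenberg chains
$C\mathfrak b=S^{\geq1}(\mathfrak b[1])$ form a dg Gerstenhaber
coalgebra. Dually to $\Har$, the Lie cobar construction $\Omega$ turns
such coalgebras into dg Lie bialgebras \cite{T}. The counit
$\Omega C\mathfrak b\to\mathfrak b$ is a quasi-isomorphism of dg Lie
bialgebras. Put
\[
\fa=\Omega C\fe,\qquad\cR=Q(\fa).
\]
Both live in degrees $\leq0$, and $\fe$ sits in $\fa$ as a dg Lie
subcoalgebra.

\begin{lem}\label{lem:Psi}
There are a star product $\star=m+\gamma$ on $M$ and a morphism of dg
Lie bialgebras $\Psi:\fa\to(\fL\hh,d_\gamma)$. Modulo $\hbar$, $\Psi$
sends the one-letter words $f\in A$ and $\xi\in\Gamma(E)$ to $f$ and
$\rho\xi$.
\end{lem}

\begin{proof}
Proposition \ref{prop:zig} gives morphisms of dg Lie bialgebras
\[
\Har T\leftarrow\Har\CE\Xi\to\Har\CE\fL\leftarrow\fL
\]
that are quasi-isomorphisms on cogenerators. After applying $C$, they
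become $\infty$-quasi-isomorphisms of homotopy Gerstenhaber algebras,
and these are invertible up to homotopy \cite[Section 10.4]{LV}. We get
a morphism of dg Gerstenhaber coalgebras $F:C\Har T\to C\fL$ which is
the identity on $A$ and $\fX$.

The base of a Lie bialgebroid has a Poisson structure $\pi$, for which
$\rho\,d_*=[\pi,\rho(\cdot)]$. Put $\Pi=\hbar\pi$. Adjoin units to both
coalgebras. The element $e^\Pi$ is closed, grouplike and has zero
cobracket, so the same holds for $F(e^\Pi)$. Hence
$F(e^\Pi)=e^\gamma$, where $\gamma\in\hbar D^2\hh$ is a Maurer--Cartan
element. Multiplications by $e^\Pi$ and $e^\gamma$ preserve the
coproducts and cobrackets. So $x\mapsto e^{-\gamma}F(e^\Pi x)$ is a
morphism of Gerstenhaber coalgebras, and it intertwines the
differentials twisted by $\Pi$ and $\gamma$. Precompose it with the map
on $C\fe$ induced by $\rho$, apply $\Omega$, and compose with the
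counit.
\end{proof}

Quantizing $\Psi$ gives a morphism of dg Hopf algebras
$\cR\to(\cH\hh,d_\gamma)$, which we compose with $\op$. An element
$u\in\cR^0$ goes to an operator $u\act$ on $A_\hbar$, and
$u\in\cR^{-1}$ goes to a function $\tau(u)\in A_\hbar$. Extend $\act$
and $\tau$ by zero to the other degrees. By (\ref{eq:op}), $A_\hbar$ is
a module algebra over $\cR$ (forgetting the differential), and
\begin{align}
\tau(uv)&=u\act\tau(v)+\tau(u)\epsilon(v),\label{eq:t1}\\
(du)\act a&=\tau(u_1)\star(u_2\act a)-(u_1\act a)\star\tau(u_2),
\label{eq:t2}\\
\tau(du)&=\tau(u_1)\star\tau(u_2).\label{eq:t3}
\end{align}

Any module algebra gives a bialgebroid
$\cW=A_\hbar\otimes\cR\otimes A_\hbar$ over $A_\hbar$, by the
construction of Connes and Moscovici \cite{CM}. We write
$a\otimes u\otimes b=\alpha(a)\beta(b)u$. Here $\alpha$ is a
homomorphism, $\beta$ is an antihomomorphism, their images commute, and
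\begin{gather}
u\,\alpha(a)=\alpha(u_1\act a)\,u_2,\qquad
u\,\beta(b)=\beta(u_2\act b)\,u_1,\label{eq:rel}\\
\Delta(a\otimes u\otimes b)=(a\otimes u_1\otimes1)\otimes_{A_\hbar}
(1\otimes u_2\otimes b),\qquad
\epsilon(a\otimes u\otimes b)=\epsilon(u)\,a\star b.\notag
\end{gather}
Define $\partial$ on $\cW$, linear over $\alpha$ and $\beta$ from the
left, by
\[
\partial u=du-\alpha(\tau u_1)\,u_2+(-1)^{|u_1|}\beta(\tau u_2)\,u_1 .
\]
By (\ref{eq:t1}), each of the three terms is a derivation
$\cR\to\cW$. By (\ref{eq:t2}), their sum is compatible with the
relations (\ref{eq:rel}). So $\partial$ is a derivation of $\cW$. By
(\ref{eq:t3}), $\partial^2=0$. Clearly $\epsilon\partial=0$. Finally,
$\partial$ is a coderivation, because in
$(\partial\otimes1+1\otimes\partial)\Delta u$ the two terms with $\tau$
in the middle cancel in the tensor product over $A_\hbar$. Therefore
\[
U=H^0(\cW)=\cW^0/\partial\cW^{-1}
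\]
is a bialgebroid over $A_\hbar$. We have to show that it has the right
size.

\begin{lem}\label{lem:flat}
The cohomology of $\cW/\hbar\cW$ is concentrated in degree $0$. It has
an increasing multiplicative filtration whose associated graded algebra
is $\Gamma(SE)$. The symbol of the one-letter word $\xi\in\Gamma(E)$ is
$\xi$.
\end{lem}

\begin{proof}
In this proof everything is reduced modulo $\hbar$. An element of $\fa$
is built from words of $\fe$. If these have $l_1,\dots,l_n$ letters, of
which $w_1,\dots,w_n$ are in $\Gamma(E)$, define its \emph{weight} and
\emph{length} by
\[
w=1+\sum(w_i-1),\qquad l=1+\sum(l_i-1)\geq1 .
\]
The cobracket preserves both, and the bracket lowers both by one. The
differential preserves $w$. Its part induced by $d'$ lowers $l$ by one,
and the rest preserves $l$. We have $w\geq\deg+l$, and $w=\deg+1$ only
for Lie polynomials in one-letter words.

Extend $w$ and $l$ additively to $\cR=S\fa$. In each degree the weights
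are bounded below. In degree $-1$ they are non-negative, and the weight
$0$ part consists of Lie polynomials in one-letter words. On this part
$\tau$ is, by Lemma \ref{lem:Psi}, the composition
$\fa\to\Har\cG\to A$. So the increasing filtration of $\cW$ by weight
is preserved by $\partial$ and is multiplicative. In $\gr\cW$, the map
$\tau$ is replaced by the composition just described, and only the
bracket-free terms of the quantization formulas survive.

These terms define $Q(\fa^\flat)$, where $\flat$ means that the bracket
is set to zero. They cannot lower the polynomial degree in $S\fa$.
Hence the projection $Q(\fa^\flat)\to\fa$ kills products of elements of
the augmentation ideal, and takes $\Delta-\Delta^{\rm op}$ to $\delta$.
By the PBW theorem, $Q(\fa^\flat)$ is the coenveloping Hopf algebra of
the Lie coalgebra $\fa$. In the same way, $Q((\Har\cG)^\flat)$ is the
bar construction $T^c(\cG[1])$ with the shuffle product. So
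$\fa\to\Har\cG$ induces a morphism of dg algebras
\begin{equation}\label{eq:bar}
\gr\cW\to A\otimes T^c(\cG[1])\otimes A
\end{equation}
to the two-sided bar complex of $\cG$ with coefficients in
$A=\cG/\cG^{\geq1}$.

Filter both sides of (\ref{eq:bar}) by length, counting a letter
$x\in\cG$ as $\max(|x|,1)$. The terms with $d'$ or $\tau$ lower the
length. What is left is $A\otimes S(\cdot)\otimes A$ applied to
\[
\Omega C(\fe,0)\to(\fe,0)\to(\Har\cG,d'').
\]
The first arrow is the counit. The second is a quasi-isomorphism by
Lemma \ref{lem:kos}. Hence (\ref{eq:bar}) is a quasi-isomorphism.

The bar complex computes $\operatorname{Tor}^{\cG}(A,A)$. By the Koszul
resolution this is $\Gamma(SE)$, placed in total degree $0$, with
$\xi_1\cdots\xi_n$ represented by the shuffle product of the $\xi_i$.
So the spectral sequence of the weight filtration degenerates, and the
lemma follows.
\end{proof}

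\begin{proof}[Proof of Theorem \ref{thm:xu}]
The complex $\cW$ consists of topologically free modules. By Lemma
\ref{lem:flat} and the perturbation lemma, $U\cong U_0\hh$, where
$U_0=H^0(\cW/\hbar\cW)$.

Let us identify $U_0$. Its weight $0$ part is $\alpha(A)=\beta(A)$. Let
$j\xi\in U_0$ be the class of the one-letter word $\xi\in\Gamma(E)$. It
is primitive, and $[j\xi,\alpha f]=\alpha(\rho(\xi)f)$ by
(\ref{eq:rel}). By Lemma \ref{lem:S}, $[j\xi,j\eta]$ is the class of
the bracket of $\xi$ and $\eta$ in $\fa$. The elements
\[
j(f\xi)-\alpha(f)\,j\xi,\qquad j[\xi,\eta]-[j\xi,j\eta]
\]
have weight at most $1$, and (\ref{eq:bar}) shows that their symbols
vanish. So they lie in $\alpha(A)$. The counit kills them, hence they
are zero. We get a filtered morphism of bialgebroids $UE\to U_0$. By
Lemma \ref{lem:flat}, the composition
$\Gamma(SE)\to\gr UE\to\gr U_0$ is bijective. Its first arrow is onto,
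so $UE\cong U_0$.

It remains to check (\ref{eq:lim}). For $f\in A$, the one-letter word
$[f]\in\fe$ is primitive in $\cR$, with $d[f]=\hbar[d_*f]$ and
$\tau[f]=f+O(\hbar)$. So $\partial[f]=0$ in $U$ gives
$\alpha(f)-\beta(f)=\hbar\,d_*f+O(\hbar^2)$.

For $\xi\in\Gamma(E)$, write $d_*\xi=\sum\eta_i\wedge\zeta_i$. The
element $[\xi]+\hbar\sum[\eta_i|\zeta_i]$ is killed by $d''$ modulo
$\hbar^2$, so it lifts to some $\tilde\xi\in\fe$. We have
\[
\delta\tilde\xi=\hbar\sum(\eta_i\otimes\zeta_i-\zeta_i\otimes\eta_i)
+O(\hbar^2),
\]
and the higher iterated cobrackets of $\tilde\xi$ are $O(\hbar^2)$.
Hence $\tilde\xi$ is primitive in $\cR$ modulo $\hbar$, and
$(\Delta-\Delta^{\rm op})\tilde\xi=\delta\tilde\xi+O(\hbar^2)$. Its
class in $U$ lifts $\xi$ and satisfies (\ref{eq:lim}). Since $UE$ is
cocommutative, the skew part of $\Delta^1\xi$ does not depend on the
choice of the lift.
\end{proof}

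\section{Open ends}

Theorem \ref{thm:galois} quantizes every Poisson action up to homotopy,
while Theorem \ref{thm:proper} gives a true quantum action only in the
proper case. As is pointed out in \cite{S}, a true action cannot be
expected in general. We have not decided whether one exists for every
Poisson homogeneous space with non-compact stabilizer.

Theorem \ref{thm:xu} uses the finite dimension of $M$, through
Proposition \ref{prop:zig}. It therefore says nothing about universal
formulas for arbitrary Lie--Rinehart bialgebras, which are discussed in
\cite{Mo}. We have not classified the quantizations of a Lie
bialgebroid. It would also be natural to quantize Poisson groupoids
globally, and their proper actions; this would be a common
generalization of Theorems \ref{thm:proper} and \ref{thm:xu}.

\end{document}
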